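\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Wcal}{\mathscr{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\dep}{\mathrm{depth}}

\begin{document}
\title[]{Linear forms in $p$-adic logarithms for almost all $p$ and improvements on largest prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known bounds for linear forms in $p$-adic logarithms contain a factor close to $p$ and a factor $\log B$, where $B$ bounds the coefficients. We show that for any given linear form, both factors can be deleted for all but an arbitrarily small proportion of the primes beyond a constant multiple of $\log B$. This gives a power saving in the bound for the smooth part of a sum of two $S$-units, and it raises Stewart's exponent for the largest prime factor of a binary recurrence from $1/2$ to $3/5$. It also shows that $L_p(1,\chi)$ has bounded valuation outside a set of primes of small density. All results are unconditional and effective.
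\end{abstract}

\maketitle

\section{Introduction}

We write $\nu_p$ for the $p$-adic valuation, $h$ for the absolute logarithmic height, and $\Pcal(n)$ for the largest prime factor of $n$, with $\Pcal(\pm1)=1$. Let $\alpha_1,\dots,\alpha_r$ be multiplicatively independent positive rational numbers, let $b_1,\dots,b_r$ be integers, not all zero, and put
\begin{equation}\label{EqnData}
\xi=\alpha_1^{b_1}\cdots\alpha_r^{b_r},\qquad A_i=\max\{1,h(\alpha_i)\},\qquad \Omega=A_1\cdots A_r .
\end{equation}
Let $B\ge 3$ be an upper bound for all the $|b_i|$ and $A_i$. Bounding $\nu_p(\xi-1)$ is a basic problem in effective Diophantine analysis. Yu's theorem \cite{Yu} gives
\begin{equation}\label{EqnYu}
\nu_p(\xi-1)\ll_r \frac{p}{(\log p)^2}\cdot\Omega\cdot\log B .
\end{equation}
The weak point of this estimate is the factor $p$, which comes from the size of the residue field. It is responsible, for instance, for the factor $\min\{\Pcal(a),\Pcal(b),\Pcal(c)\}$ in the subexponential $ABC$ bounds of Stewart--Yu \cite{StewartYu} and Pasten \cite{Pasten}. The best saving that we know of in the literature has size $\exp(c\log p/\log\log p)$ and is due to Stewart \cite{StewartActa}.

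Jaswal \cite{Jaswal} recently found that for a single logarithm one can do much better on average: $\nu_p(\xi^{p-1}-1)\ll_\epsilon h(\xi)$ outside a proportion $\epsilon$ of the primes. For a product as in \eqref{EqnData} the height can be of order $B$, so this trades the factor $p$ for an exponentially worse dependence on the exponents. We prove that neither factor is needed.

\begin{theorem}\label{Thm1}
Let $\epsilon>0$. There is a number $\kappa$, depending only on $r$ and $\epsilon$, with the following property. If $Y\ge\kappa\log B$, then
$$
\nu_p(\xi^{p-1}-1)\le \kappa\cdot\Omega
$$
for all but at most $\epsilon Y/\log Y$ of the primes $p\in(Y,2Y]$ at which the $\alpha_i$ are units.
\end{theorem}

For fixed $\alpha_i$ the range of $Y$ is optimal up to a constant factor, as one sees by multiplying the $b_i$ by a power of $\prod_{Y<p\le 2Y}p$.

Theorem \ref{Thm1} is a case of a quantitative result over number fields. Let $K$ be a Galois number field of degree $d$. Let $\alpha_1,\dots,\alpha_r\in K^\times$ be multiplicatively independent, with $A_i$ and $\Omega$ as in \eqref{EqnData}. Let $\beta=(\beta_1,\dots,\beta_r)\in O_K^r$ be non-zero, and let $B\ge3$ bound the $A_i$ and the absolute values of all conjugates of the $\beta_i$. Call a prime $p$ \emph{admissible} if it is odd, it is unramified in $K$, and the $\alpha_i$ are units at all primes above it. For such $p$, and for $\pfrak\mid p$ with Frobenius automorphism $\sigma_\pfrak$, define
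$$
\dep(\pfrak)=\min\Big\{\nu_\pfrak\Big(\sum_i\beta_i\log_\pfrak\alpha_i\Big),\ \nu_\pfrak\Big(\sum_i\beta_i\log_\pfrak\sigma_\pfrak(\alpha_i)\Big)\Big\},\qquad \dep(p)=\max_{\pfrak\mid p}\dep(\pfrak).
$$
The two valuations in the minimum agree when the $\beta_i$ are rational integers.

\begin{theorem}\label{Thm2}
There is a number $\kappa$, depending only on $r$ and $d$, such that for all $Y\ge2$ and $t\ge2$ we have
$$
\sum_{\substack{Y<p\le 2Y,\ p\text{ admissible}\\ \dep(p)\ge t\Omega}}\log p\ \le\ \kappa\cdot\left(Y\Big(\frac{\log t}{t}\Big)^{1/(r+1)}+\log(BY)\right).
$$
\end{theorem}

The proof constructs one non-zero determinant that is highly divisible by every prime in the sum. We take from \cite{Jaswal}, which covers $K=\Q$, $r=1$ and builds on work of Matsusaka and Bachmann, the idea of letting each prime act on the rows through the shift $a\mapsto a+p$, together with the use of Matveev's polynomials. We combine this with Baker's device of differentiating along the hyperplane defined by the linear form. The point is that, after a twist by Frobenius, the shift by $p$ moves a point almost exactly along that hyperplane. The coefficients $\beta_i$ then enter only through the derivatives, and their cost $\log B$ is paid once for all the primes together. Non-vanishing comes from Philippon's zero estimate, after an extremal choice of lattice in the manner of Philippon and Waldschmidt \cite{PW}.

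Our first application concerns small prime factors of $ABC$ triples. Summing \eqref{EqnYu} over $p\le Y$ bounds the left side below by $\Omega Y^2$, up to logarithmic factors. We save a power of $Y$.

\begin{theorem}\label{Thm3}
Let $x<y$ be coprime positive integers, let $p_1,\dots,p_r$ be the primes dividing $xy$, and let $\Omega=\prod_i\max\{1,\log p_i\}$. There is a number $\kappa$, depending only on $r$, such that for all $Y\ge2$ we have
$$
\sum_{p\le Y}\nu_p(x+y)\log p\le\kappa\cdot\Omega\cdot Y^{2-1/(r+1)}\big(\log(Y\log y)\big)^2 .
$$
\end{theorem}

\begin{corollary}\label{Coro4}
For each $r$ there is $\kappa>0$ such that, if $x<y$ are coprime, $xy$ has exactly $r$ prime factors, and $y$ is large in terms of $r$, then
$$
\Pcal(xy(x+y))\ge\kappa\cdot\left(\frac{\log y}{(\log\log y)^{r+2}}\right)^{(r+1)/(2r+1)} .
$$
\end{corollary}

Next, let $u_n=a\theta^n+b\eta^n$ be a non-degenerate binary recurrence sequence of integers. This means that $\theta,\eta$ are the roots of a monic quadratic polynomial over $\Z$, that $ab\theta\eta\ne0$, and that $\theta/\eta$ is not a root of unity. Stewart \cite{StewartRec} proved that
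$$
\Pcal(u_n)>n^{1/2}\exp\left(\frac{\log n}{104\log\log n}\right)
$$
for all large $n$. We raise the exponent.

\begin{theorem}\label{Thm5}
There is a number $\kappa>0$, depending only on the sequence, such that for all large $n$ we have
$$
\Pcal(u_n)\ge\kappa\cdot\frac{n^{3/5}}{(\log n)^{9/5}} .
$$
\end{theorem}

Algebraic coefficients lead to an application of a different kind. Brumer \cite{Brumer} proved that $L_p(1,\chi)\neq 0$ for every non-trivial even Dirichlet character $\chi$, and a conjecture of Gras \cite{Gras} predicts that this value is a unit for all large $p$.

\begin{corollary}\label{Coro6}
Let $\chi$ be a non-trivial even primitive Dirichlet character and let $\epsilon>0$. There is a number $T$ such that, outside a set of primes $p$ of upper density at most $\epsilon$, we have $\nu_p(L_p(1,\chi))\le T$ for every embedding of the values of $\chi$ in $\C_p$.
\end{corollary}

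These results have clear limits. The exceptional primes depend on the linear form, so we do not remove the factor $p$ for any individual prime. Since our bounds deteriorate with $r$, they do not improve the estimates of \cite{Pasten,PastenImprovement} for $\Pcal(n^2+1)$, or those of \cite{PastenABC} for general $ABC$ triples.

Moreover, proofs of Vojta's conjecture, and hence of $ABC$, have just been announced (see \cite{OpenAI} and the discussion in \cite{Mello}). We have not checked them and we do not use them. The $ABC$ conjecture would give the exponent $1-\epsilon$ in Corollary \ref{Coro4} and Theorem \ref{Thm5}. Our other results lie in a range that its error term does not reach. For example, $ABC$ bounds the sum in Theorem \ref{Thm3} only up to an error $\epsilon\log y$, while our bound is polynomial in $\log\log y$.

All constants in this paper are effectively computable.

\section{Preliminaries}

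Absolute values $|\cdot|_v$ on $K$ extend the usual ones on $\Q$, and $n_v=[K_v:\Q_v]/d$. Thus $h(x)=\sum_v n_v\log\max\{1,|x|_v\}$. If $\pfrak$ lies above an odd unramified prime $p$, we write $O_\pfrak$ for the completed local ring. The logarithm $\log_\pfrak:O_\pfrak^\times\to pO_\pfrak$ is a homomorphism that kills roots of unity. On $1+pO_\pfrak$ it has inverse $\exp$ and satisfies $\nu_\pfrak(\log_\pfrak x)=\nu_\pfrak(x-1)$.

\subsection{Bounds coming from a zero estimate}

Let $G=\G_a\times\G_m^n$ over $\C$, with coordinates $X,Z_1,\dots,Z_n$. A connected algebraic subgroup of $G$ has the form $H=H_0\times H_1$, where $H_0$ is $0$ or $\G_a$ and $H_1$ is a subtorus. The characters trivial on $H_1$ form a primitive sublattice of $\Z^n$, say of rank $n'$. For $J\subseteq\{1,\dots,n\}$ with $\#J=n'$, let $m_J$ be the minor indexed by $J$ of a basis matrix of this lattice, with $m_\emptyset=1$.

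The $|m_J|$ are the multidegrees of $H_1$ in $(\mathbb{P}^1)^n$. Hence Th\'eor\`eme 2.1 of \cite{Philippon} (see also Chapter 8 of \cite{Waldschmidt}) gives the following.

\begin{theorem}[Zero estimate]\label{ThmZero}
Let $\Wcal$ be a subspace of $\Lie G$ and let $\Sigma\subseteq G(\C)$ be a finite set containing the identity. Let $S_0\ge0$ and $D_0,\dots,D_n\ge1$ be integers. Suppose that a non-zero polynomial, of degree at most $D_0$ in $X$ and at most $D_j$ in $Z_j$, vanishes to order greater than $(n+1)S_0$ along $\Wcal$ at every sum of $n+1$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H=H_0\times H_1\ne G$ such that
$$
(S_0+1)^f\cdot\#(\Sigma\bmod H)\cdot\sum_{\#J=n'}\frac{|m_J|}{\prod_{j\in J}D_j}\ \ll_n\ D_0^{\,u},
$$
where $f=\dim\Wcal/(\Wcal\cap\Lie H)$ and $u=1-\dim H_0$.
\end{theorem}

\subsection{Bounds coming from Matveev's polynomials}

Fix an integer $k\ge1$ and let $\ell=\mathrm{lcm}(1,\dots,k)$, so that $\log\ell\ll k$. For $i\ge0$ the polynomial
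$$
F_i(X)=\binom{X}{k}^{\lfloor i/k\rfloor}\binom{X}{i-k\lfloor i/k\rfloor}
$$
has degree $i$. Let $F_i^{[j]}(a)$ be the coefficient of $U^j$ in $F_i(a+\ell U)$. We recall a standard lemma with its proof (cf.\ Lemma 9.8 in \cite{Waldschmidt} and Lemma 4.1 in \cite{Jaswal}).

\begin{lemma}\label{LemmaMatveev}
If $a$ is an integer with $0\le a\le A$, then $F_i^{[j]}(a)$ is an integer and
$$
|F_i^{[j]}(a)|\le\ell^{\,j}\big(e(A+k+1)/k\big)^{i+k}.
$$
\end{lemma}

\begin{proof}
For $1\le v\le k$ we have $\binom{\ell U}{v}=\frac{\ell U}{v}\prod_{w=1}^{v-1}(\frac{\ell U}{w}-1)\in\Z[U]$, and integrality follows from Vandermonde's identity. For $|U|=1$ and $l\le k$ we have
$$
\left|\binom{a+U}{l}\right|\le\frac{(A+k+1)^k}{k!}\le\big(e(A+k+1)/k\big)^k .
$$
As $F_i$ is a product of at most $i/k+1$ such factors, the bound follows from Cauchy's inequality.
\end{proof}

\subsection{Bounds for one place at a time}

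The next two results are needed only for the applications. The first follows from Theorem 4.2.1 in \cite{EvertseGyory}, and the second from Th\'eor\`eme 3 in \cite{BugeaudLaurent}.

\begin{theorem}[Approximation bound]\label{ThmLFL}
Let $\alpha_i,\Omega,B$ be as in Theorem \ref{Thm2}, with $\beta=(b_1,\dots,b_r)\in\Z^r\setminus\{0\}$. Let $\xi=\zeta\alpha_1^{b_1}\cdots\alpha_r^{b_r}$, where $\zeta\in K$ is a root of unity. For every archimedean place $v$ and every prime ideal $\pfrak$ we have
$$
-\log|\xi-1|_v\ll_{r,d}\Omega\log B,\qquad \nu_\pfrak(\xi-1)\ll_{r,d}\Omega\cdot\Norm(\pfrak)\log(\Norm(\pfrak)B).
$$
\end{theorem}

\begin{theorem}[Bound for two logarithms]\label{ThmBL}
Let $\alpha_1,\alpha_2\in K^\times$ be multiplicatively independent, let $\pfrak\mid p$, and let $g\ge1$ be an integer with $\alpha_1^g\equiv\alpha_2^g\equiv1\bmod\pfrak$. For positive integers $b_1,b_2\le B$ we have
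$$
\nu_\pfrak(\alpha_1^{b_1}-\alpha_2^{b_2})\ll g\,(\log(pB))^2,
$$
where the implicit constant depends only on $K$, $\alpha_1$ and $\alpha_2$.
\end{theorem}

\section{Linear forms for almost all $p$}

We keep the notation of Theorem \ref{Thm2} and fix an embedding $K\subseteq\C$. In this section implicit constants depend only on $r$ and $d$, while $c_0,c_1,c_2$ depend only on $r$.

\begin{proposition}\label{PropMain}
There is a number $\rho_0\ge3$, depending only on $r$, with the following property. Let $\rho\ge\rho_0$, let $Y\ge\rho\log\rho$, and let $\sigma\in\mathrm{Gal}(K/\Q)$. Let $\Ecal$ be a set of admissible primes in $(Y,2Y]$. Suppose that above each $p\in\Ecal$ there is a prime $\pfrak$ with
$$
\sigma_\pfrak=\sigma\qquad\text{and}\qquad\dep(\pfrak)\ge2\Omega\rho^{r+1}\log\rho .
$$
Then $\sum_{p\in\Ecal}\log p\ll Y/\rho+\log(BY)$.
\end{proposition}

The proof occupies the next five subsections. We fix one such $\pfrak$ above each $p\in\Ecal$.

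\subsection{Choice of a lattice}

Give $\C^r$ the norm $\|x\|^2=\sum_iA_i^2|x_i|^2$. Then $\det\Z^r=\Omega$, and every non-zero sublattice of $\Z^r$ has determinant at least $1$. Among the primitive sublattices $\Lambda\subseteq\Z^r$ with $\beta\in\Lambda\otimes K$, choose one for which $\rho^{\mathrm{rk}\,\Lambda}\det\Lambda$ is minimal. Put
$$
n=\mathrm{rk}\,\Lambda\ge1,\qquad\Delta=\det\Lambda,\qquad Q=\rho^n\Delta\le\rho^r\Omega .
$$
By Hermite's reduction, $\Lambda$ has a basis $e_1,\dots,e_n$ with $\prod_j\|e_j\|\le c_0\Delta$. Define $\gamma_j=\prod_i\alpha_i^{e_{j,i}}$. The $\gamma_j$ are multiplicatively independent and $h(\gamma_j)\ll\|e_j\|$.

Write $\beta=\sum_j\beta_j'e_j$. Since $\Lambda$ is primitive, the $\beta_j'$ lie in $O_K$. By Cramer's rule and Hadamard's inequality, all their conjugates are $\ll B^2$ in absolute value. After reordering we may assume $\beta_n'\ne0$.

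The primes $p\in\Ecal$ with $\pfrak\mid\beta_n'$ contribute at most $\log|\Norm(\beta_n')|\ll\log B$ to the sum, and we remove them from $\Ecal$. Finally, set
$$
S=\lceil\rho Q\log\rho\rceil,\qquad L=S/\rho .
$$
Then
\begin{equation}\label{EqnS}
Q\log\rho\le L\le2Q\log\rho,\qquad S\le2YQ,\qquad S\le2\Omega\rho^{r+1}\log\rho .
\end{equation}
The last inequality shows that for every $p\in\Ecal$ we have
\begin{equation}\label{EqnSmall}
\sum_j\beta_j'\log_\pfrak\gamma_j\equiv\sum_j\beta_j'\log_\pfrak\sigma(\gamma_j)\equiv0\bmod p^S .
\end{equation}

\subsection{The matrix}

Let $M$ be a positive integer, depending only on $r$, to be fixed in Lemma \ref{LemmaRank}. With $c_1=2(2r+3)3^r$, put
$$
R=c_1MYS^n,\qquad D_0=\lceil2c_0c_1MYQ\rceil,\qquad D_j=\lfloor L/\|e_j\|\rfloor\quad(1\le j\le n).
$$
As $\|e_j\|\le c_0\Delta\le c_0Q$, all the $D_j$ are positive once $\log\rho_0\ge c_0$.

The columns of our matrix are indexed by the pairs $(i,\lambda)\in\Z\times\Z^n$ with $0\le i\le D_0$ and $0\le\lambda_j\le D_j$. Their number $N$ satisfies
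\begin{equation}\label{EqnN}
N\ge\frac{D_0L^n}{c_0\Delta}=\frac{D_0S^n}{c_0Q}\ge2R .
\end{equation}
Since $\rho\le Y$ and $\Omega\le B^r$, both $\log L$ and $\log N$ are $\ll\log(BY)$.

We use Matveev's polynomials with $k=\lceil Y/\rho\rceil\le Y$. In particular, no prime of $\Ecal$ divides $\ell$. For $1\le j<n$ and integers $a,s\ge0$ put
$$
\mu_j(\lambda)=\beta_n'\lambda_j-\beta_j'\lambda_n,\qquad g(a,s)=\big(\gamma_1^a\sigma(\gamma_1)^s,\dots,\gamma_n^a\sigma(\gamma_n)^s\big)\in\G_m^n(K).
$$
For $\tau=(\tau_0,\dots,\tau_{n-1})\in\Z_{\ge0}^n$ write $|\tau|=\sum_j\tau_j$, and let $\mathbf{v}(a,s,\tau)\in K^N$ be the vector with entries
$$
\mathbf{v}(a,s,\tau)_{i,\lambda}=F_i^{[\tau_0]}(a)\cdot\prod_{j=1}^{n-1}\mu_j(\lambda)^{\tau_j}\cdot g(a,s)^\lambda .
$$
The rows of the matrix are the vectors $\mathbf{v}(a,s,\tau)$ with
\begin{equation}\label{EqnRows}
a\le(n+1)MY,\qquad s\le(n+1)M,\qquad|\tau|\le S .
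\end{equation}

\subsection{The rank}

\begin{lemma}\label{LemmaRank}
If $M$ and $\rho_0$ are large enough in terms of $r$, then the rows \eqref{EqnRows} span $K^N$.
\end{lemma}

\begin{proof}
Let $W\subseteq\Lie\G_m^n=\C^n$ be the hyperplane $\sum_j\beta_j'z_j=0$ and let $\Wcal=\Lie\G_a\oplus W$. The derivations
$$
\beta_n'Z_j\frac{\partial}{\partial Z_j}-\beta_j'Z_n\frac{\partial}{\partial Z_n}\qquad(1\le j<n)
$$
form a basis of $W$, and they multiply $Z^\lambda$ by $\mu_j(\lambda)$.

Suppose that the rows do not span. Then some non-zero polynomial $\sum c_{i,\lambda}F_i(X)Z^\lambda$ vanishes to order greater than $S$ along $\Wcal$ at all the points $(a,g(a,s))$ allowed by \eqref{EqnRows}. We apply Theorem \ref{ThmZero} with $S_0=\lfloor S/(n+1)\rfloor$ and
$$
\Sigma=\{(a,g(a,s)):0\le a\le MY,\ 0\le s\le M\}.
$$
Let $H=H_0\times H_1$ be the resulting subgroup. Through the basis $(e_j)$, the characters trivial on $H_1$ form a primitive sublattice $\Lambda'\subseteq\Lambda$ of rank $n'$. Let $\Delta'$ be its determinant, with $\Delta'=1$ if $n'=0$. Expanding the wedge product of a basis of $\Lambda'$ gives
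$$
\Delta'\le\sum_J|m_J|\prod_{j\in J}\|e_j\|\le L^{n'}\sum_J\frac{|m_J|}{\prod_{j\in J}D_j}.
$$
Put $f_1=\dim W/(W\cap\Lie H_1)$, so that $f=u+f_1$. We obtain
\begin{equation}\label{EqnObstruction}
S^{u+f_1}\cdot\#(\Sigma\bmod H)\cdot\frac{\Delta'}{L^{n'}}\le c_2(MYQ)^u,
\end{equation}
where $c_2$ does not depend on $M$.

If $n'=0$, then $H_0=0$, $u=1$, $f_1=0$ and $\#(\Sigma\bmod H)\ge MY$. So $S\le c_2Q$, which is false once $\rho_0>c_2$.

Assume now that $n'\ge1$. We claim that
\begin{equation}\label{EqnExtremal}
S^{f_1}\Delta'/L^{n'}\ge Q/S .
\end{equation}
If $\Lie H_1\not\subseteq W$, then $f_1=n'$ and the left side is $\rho^{n'}\Delta'\ge1\ge Q/S$. If $\Lie H_1\subseteq W$, then $f_1=n'-1$ and $\beta\in\Lambda'\otimes K$. In this case the left side is $\rho^{n'}\Delta'/S$, which is at least $Q/S$ by the minimality of $\Lambda$. This proves the claim.

By multiplicative independence, no non-zero power of $(\gamma_j)_j$ or of $(\sigma(\gamma_j))_j$ lies in $H_1$. If $u=1$, it follows that all the points of $\Sigma$ are distinct modulo $H$. There are at least $M^2Y$ of them, so \eqref{EqnObstruction} and \eqref{EqnExtremal} give $M\le c_2$.

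If $u=0$, the points with $s=0$ are distinct modulo $H$. Hence $MYQ/S\le c_2$, and \eqref{EqnS} gives $M\le2c_2$. Taking $M>2c_2$ excludes both cases.
\end{proof}

We choose $N$ linearly independent rows and let $\delta\in K^\times$ be their determinant.

\subsection{Divisibility}

\begin{lemma}\label{LemmaDiv}
For every $p\in\Ecal$ we have $\nu_\pfrak(\delta)\ge SN/2$.
\end{lemma}

\begin{proof}
All the vectors $\mathbf{v}(a,s,\tau)$ have entries in $O_\pfrak$. Since $\sigma=\sigma_\pfrak$, we have $\gamma_j^p\equiv\sigma(\gamma_j)\bmod\pfrak$. Thus
$$
\gamma_j^p/\sigma(\gamma_j)=\exp(z_j),\qquad z_j=p\log_\pfrak\gamma_j-\log_\pfrak\sigma(\gamma_j)\in pO_\pfrak .
$$
By \eqref{EqnSmall} we have $\sum_j\beta_j'z_j\equiv0\bmod p^S$. As $\beta_n'$ is a unit at $\pfrak$, it follows that
\begin{equation}\label{EqnHyperplane}
\sum_{j=1}^n\lambda_jz_j=\sum_{j=1}^{n-1}\mu_j(\lambda)\frac{z_j}{\beta_n'}+\frac{\lambda_n}{\beta_n'}\sum_{j=1}^n\beta_j'z_j\equiv\sum_{j=1}^{n-1}\mu_j(\lambda)\frac{z_j}{\beta_n'}\bmod p^S .
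\end{equation}

Take a row as in \eqref{EqnRows} and write $a=a_0+mp$ with $0\le a_0<p$. Then $0\le m\le(n+1)M$, and
\begin{align*}
g(a,s)^\lambda&=g(a_0,s+m)^\lambda\exp\Big(m\sum_j\lambda_jz_j\Big),\\
F_i(a+\ell U)&=\sum_{l\ge0}F_i^{[l]}(a_0)\,(U+mp/\ell)^l .
\end{align*}
Inserting \eqref{EqnHyperplane} and expanding the exponential, we find
$$
\mathbf{v}(a,s,\tau)\equiv\sum_{\omega\in\Z_{\ge0}^n}C_\omega\,\mathbf{v}(a_0,s+m,\tau+\omega)\bmod p^S,
$$
where
$$
C_\omega=\binom{\tau_0+\omega_0}{\tau_0}\Big(\frac{mp}{\ell}\Big)^{\omega_0}\prod_{j=1}^{n-1}\frac{(mz_j/\beta_n')^{\omega_j}}{\omega_j!}.
$$
Since $p$ is odd we have $\nu_p(\omega_j!)\le\omega_j/2$. As $p\nmid\ell$, we get $\nu_\pfrak(C_\omega)\ge|\omega|/2$, so the terms with $|\omega|\ge2S$ can be dropped.

Therefore, modulo $p^S$, every row is an $O_\pfrak$-linear combination of the vectors $\mathbf{v}(a_0,s',\tau')$ with
$$
0\le a_0<p,\qquad0\le s'\le2(n+1)M,\qquad|\tau'|<3S .
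$$
There are at most $2Y(2(n+1)M+1)(3S)^n\le R$ of these vectors.

Write each row of $\delta$ as such a combination plus a vector divisible by $p^S$, and expand by multilinearity. A term in which more than $R$ rows are of the first kind vanishes. Hence $\nu_\pfrak(\delta)\ge S(N-R)$, and we conclude by \eqref{EqnN}.
\end{proof}

\subsection{The product formula}

\begin{proof}[Proof of Proposition \ref{PropMain}]
For each place $v$ put
$$
E_v=\prod_{j=1}^n\Big(\max\{1,|\gamma_j|_v\}^{(n+1)MY}\max\{1,|\sigma(\gamma_j)|_v\}^{(n+1)M}\Big)^{D_j}.
$$
Then $E_v\ge1$ and
$$
\sum_vn_v\log E_v\ll Y\sum_{j=1}^nD_jh(\gamma_j)\ll YL .
$$
At a finite place, every entry of the matrix has absolute value at most $E_v$.

At an archimedean place we apply Lemma \ref{LemmaMatveev} with $A=(n+1)MY$, for which $(A+k+1)/k\ll\rho$. Together with $|\mu_j(\lambda)|_v\ll B^2L$, this bounds every entry by $E_ve^\Theta$, where
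$$
\Theta\ll Sk+(D_0+k)\log\rho+S\log(BL)\ll YL+S\log(BY).
$$
Here we used $k\le2Y/\rho$, $D_0+k\ll YQ$ and \eqref{EqnS}.

We now apply the product formula to $\delta$. At the chosen primes $\pfrak$, whose weights are at least $1/d$, we use Lemma \ref{LemmaDiv}. At all other places we use the previous bounds. After division by $N$ this gives
$$
\frac{S}{2d}\sum_{p\in\Ecal}\log p\le\log N+\Theta+\sum_vn_v\log E_v\ll YL+S\log(BY).
$$
Since $L=S/\rho$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let
$$
\rho=\min\left\{\Big(\frac{t}{2\log t}\Big)^{1/(r+1)},\ \frac{Y}{\log Y}\right\}.
$$
It suffices to show that the sum is $\ll Y/\rho+\log(BY)$. If $\rho<\rho_0$, this follows from Chebyshev's bound $\sum_{p\le2Y}\log p\ll Y$.

If $\rho\ge\rho_0$, then $\rho\le\min\{t,Y\}$. Hence $\rho\log\rho\le Y$ and $2\rho^{r+1}\log\rho\le t$. Above each prime in the sum choose $\pfrak$ with $\dep(\pfrak)\ge t\Omega$. Divide the primes into $d$ classes according to $\sigma_\pfrak$, and apply Proposition \ref{PropMain} to each class.
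\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Take $K=\Q$ and $\beta_i=b_i$. For admissible $p$ we have $\dep(p)=\nu_p(\log_p\xi)=\nu_p(\xi^{p-1}-1)$. Choose $t$ large in terms of $r$ and $\epsilon$, and then choose $\kappa\ge t$ large. For $Y\ge\kappa\log B$ the bound in Theorem \ref{Thm2} is at most $\epsilon Y$. Each exceptional prime contributes at least $\log Y$ to the sum, and the result follows.
\end{proof}

\section{The smooth part of $x+y$}

Let $\xi=\zeta\alpha_1^{b_1}\cdots\alpha_r^{b_r}$ be as in Theorem \ref{ThmLFL}. For a prime $p$ put
$$
m(p)=\max_{\pfrak\mid p}\max\{0,\nu_\pfrak(\xi-1)\}.
$$
The following lemma turns a bound for one prime at a time into a better bound for the sum.

\begin{lemma}\label{LemmaSum}
Let $C,c\ge1$, and suppose that $m(p)\le C\Omega p(\log(pB))^c$ for every prime $p$. Then for $Y\ge2$ we have
$$
\sum_{\substack{p\le Y\\p\text{ admissible}}}m(p)\log p\ll\Omega\cdot Y^{2-1/(r+1)}(\log(BY))^{c+1},
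$$
where the implicit constant depends only on $r$, $d$, $C$ and $c$.
\end{lemma}

\begin{proof}
If $p$ is admissible and $\nu_\pfrak(\xi-1)\ge1$, then both $\log_\pfrak\xi$ and $\log_\pfrak\sigma_\pfrak(\xi)$ have valuation $\nu_\pfrak(\xi-1)$. Thus $\dep(p)\ge m(p)$.

Put $Z=\log(BY)$, let $2\le X\le Y/2$, and let $V=2CXZ^c$. For $p\le2X$ we have $m(p)\le V\Omega$. Hence, summing over admissible primes,
$$
\sum_{X<p\le2X}m(p)\log p=\Omega\int_0^V\sum_{\substack{X<p\le2X\\m(p)\ge t\Omega}}\log p\ dt .
$$
We use Chebyshev's bound for $t\le2$ and Theorem \ref{Thm2} for $t\ge2$. As $\log V\ll Z$, the right side is
$$
\ll\Omega\big(X+XV^{r/(r+1)}Z^{1/(r+1)}+VZ\big)\ll\Omega X^{2-1/(r+1)}Z^{c+1}.
$$
Now sum over $X=Y/2,Y/4,\dots$. The remaining primes are less than $4$, and they contribute $\ll\Omega Z^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Take $K=\Q$, $\alpha_i=p_i$, $\xi=-x/y$ and $B=5\log y$. Then $m(p)=\nu_p(x+y)$ for every $p$, and this is zero when $p\mid xy$. By Theorem \ref{ThmLFL}, Lemma \ref{LemmaSum} applies with $c=1$ and with $C$ depending only on $r$. The only inadmissible prime that can divide $x+y$ is $2$, and it contributes $\ll_r\Omega\log B$.
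\end{proof}

\begin{proof}[Proof of Corollary \ref{Coro4}]
Put $Y=\Pcal(xy(x+y))$. We may assume $Y\le\log y$, as otherwise there is nothing to prove. Then $\Omega\ll_r(\log\log y)^r$, and Theorem \ref{Thm3} gives
$$
\log y\le\log(x+y)\ll_rY^{(2r+1)/(r+1)}(\log\log y)^{r+2}.\qedhere
$$
\end{proof}

\section{The largest prime factor of a binary recurrence}

\begin{proof}[Proof of Theorem \ref{Thm5}]
Implicit constants in this proof depend on the sequence. Let $K=\Q(\theta)$, and let $\Gamma\subseteq K^\times$ be generated by $-a/b$ and $\theta/\eta$. Choose $\alpha_1,\dots,\alpha_r\in\Gamma$ forming a basis modulo torsion, so that $r\in\{1,2\}$. Put
$$
\xi=-\frac ab\Big(\frac\theta\eta\Big)^n,\qquad\text{so that}\qquad u_n=b\eta^n(1-\xi).
$$
For large $n$ we have $h(\xi)\gg n$, and $\xi=\zeta\prod_i\alpha_i^{b_i}$ with $(b_i)\neq0$ and $B\ll n$.

We first show that $m(p)\ll p(\log(pB))^2$ for all $p$. Theorem \ref{ThmLFL} gives this when $\Norm(\pfrak)=p$, and also for the finitely many inadmissible primes.

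In the remaining case $K$ is quadratic and $p$ is inert and admissible. Conjugation exchanges $\theta$ with $\eta$ and $a$ with $b$, so every element of $\Gamma$ has norm $1$. Hence $\alpha_i^{p+1}\equiv1\bmod\pfrak$. As $\zeta^{12}=1$, we have
$$
m(p)\le\nu_\pfrak\Big(\prod_i\alpha_i^{12b_i}-1\Big).
$$
If two of the exponents are non-zero, we apply Theorem \ref{ThmBL} with $g=p+1$, after inverting the $\alpha_i$ as needed. If only $b_i$ is non-zero, then Liouville's inequality gives
$$
m(p)\le\nu_\pfrak(\alpha_i^{p+1}-1)+\nu_p(12b_i)\ll p+\log B .
$$
So Lemma \ref{LemmaSum} applies with $c=2$.

Next, we have
$$
n\ll h(\xi)\le\log2+h\Big(\frac1{1-\xi}\Big)=\log2+\sum_vn_v\log\max\{1,|1-\xi|_v^{-1}\}.
$$
By Theorem \ref{ThmLFL}, the archimedean places and the places above inadmissible primes contribute $\ll\log n$ to this sum. The places above an admissible prime $p$ contribute at most $m(p)\log p$.

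If $m(p)>0$, then either $p\mid u_n$, or $p$ lies below one of the finitely many primes at which $b$ or $\eta$ is not a unit. Let $p_0\ge2$ bound the latter primes and put $Y=\max\{p_0,\Pcal(u_n)\}$. Since $r\le2$, Lemma \ref{LemmaSum} yields
$$
n\ll\log n+Y^{5/3}(\log(nY))^3 .
$$
We may assume $Y\le n$, and then $Y\gg n^{3/5}(\log n)^{-9/5}$. For large $n$ this forces $Y=\Pcal(u_n)$.
\end{proof}

\section{Values of $p$-adic $L$-functions}

\begin{proof}[Proof of Corollary \ref{Coro6}]
Let $f$ be the conductor of $\chi$, let $\zeta=e^{2\pi i/f}$, and let $K$ be the abelian field generated by $\zeta$ and the values of $\chi$. Below, $a$ runs over $(\Z/f\Z)^\times$. Let $\alpha_1,\dots,\alpha_r$ be a basis modulo torsion of the group generated by the numbers $1-\zeta^a$. Up to a root of unity we can write $1-\zeta^a=\prod_i\alpha_i^{m_{a,i}}$, and we put
$$
\beta_i=\sum_a\bar\chi(a)m_{a,i}\in O_K .
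$$
The vector $\beta$ is non-zero, because $\sum_i\beta_i\log|\alpha_i|=\sum_a\bar\chi(a)\log|1-\zeta^a|$ is a non-zero multiple of $L(1,\chi)$.

Let $p\nmid f$ be admissible. Fix an embedding of $K$ in $\C_p$ and let $\pfrak$ be the corresponding prime. Leopoldt's formula (Theorem 5.18 in \cite{Washington}) states that
$$
L_p(1,\chi)=-\Big(1-\frac{\chi(p)}p\Big)\frac{\tau(\chi)}f\cdot\mathcal{L},\qquad\mathcal{L}=\sum_a\bar\chi(a)\log_\pfrak(1-\zeta^a)=\sum_i\beta_i\log_\pfrak\alpha_i ,
$$
where the Gauss sum $\tau(\chi)$ is a unit at $\pfrak$. Since $\sigma_\pfrak(\zeta)=\zeta^p$, we have $\sum_i\beta_i\log_\pfrak\sigma_\pfrak(\alpha_i)=\chi(p)\mathcal{L}$. Therefore
$$
\nu_p(L_p(1,\chi))=\dep(\pfrak)-1 .
$$
Here $B$ is fixed. Summing Theorem \ref{Thm2} over dyadic intervals shows that the primes with $\dep(p)\ge t\Omega$ have upper density $\ll_\chi((\log t)/t)^{1/(r+1)}$. This is at most $\epsilon$ for large $t$, and we take $T=t\Omega$.
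\end{proof}

\begin{thebibliography}{99}

\bibitem{Brumer} A. Brumer, \emph{On the units of algebraic number fields}. Mathematika 14 (1967), 121--124.

\bibitem{BugeaudLaurent} Y. Bugeaud, M. Laurent, \emph{Minoration effective de la distance $p$-adique entre puissances de nombres alg\'ebriques}. J. Number Theory 61 (1996), 311--342.

\bibitem{EvertseGyory} J.-H. Evertse, K. Gy\H{o}ry, \emph{Unit equations in Diophantine number theory}. Cambridge University Press, 2015.

\bibitem{Gras} G. Gras, \emph{Les $\theta$-r\'egulateurs locaux d'un nombre alg\'ebrique: conjectures $p$-adiques}. Canad. J. Math. 68 (2016), 571--624.

\bibitem{Jaswal} M. Jaswal, \emph{The largest prime factor of $a^n-b^n$ exceeds $n^{3/2-\varepsilon}$ for almost all $n$}. Preprint (2026), arXiv:2612.21348.

\bibitem{Mello} J. Mello, \emph{On effective integral points in abelian varieties minus several ample divisors}. Preprint, arXiv:2612.40668.

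\bibitem{OpenAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}. Preprint, December 11, 2026.

\bibitem{Pasten} H. Pasten, \emph{The largest prime factor of $n^2+1$ and improvements on subexponential $ABC$}. Invent. Math. 236 (2024), 373--385.

\bibitem{PastenImprovement} H. Pasten, \emph{An improvement on the largest prime factor of $n^2+1$}. Preprint (2026), arXiv:2609.01327.

\bibitem{PastenABC} H. Pasten, \emph{A bound related to the $abc$ conjecture}. Preprint (2026), arXiv:2612.02284.

\bibitem{Philippon} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}. Bull. Soc. Math. France 114 (1986), 355--383; errata, ibid. 115 (1987), 397--398.

\bibitem{PW} P. Philippon, M. Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}. Illinois J. Math. 32 (1988), 281--314.

\bibitem{StewartActa} C. L. Stewart, \emph{On divisors of Lucas and Lehmer numbers}. Acta Math. 211 (2013), 291--314.

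\bibitem{StewartRec} C. L. Stewart, \emph{On prime factors of terms of linear recurrence sequences}. Number theory and related fields, Springer Proc. Math. Stat. 43 (2013), 341--359.

\bibitem{StewartYu} C. L. Stewart, K. Yu, \emph{On the $abc$ conjecture, II}. Duke Math. J. 108 (2001), 169--181.

\bibitem{Waldschmidt} M. Waldschmidt, \emph{Diophantine approximation on linear algebraic groups}. Grundlehren Math. Wiss. 326, Springer, 2000.

\bibitem{Washington} L. Washington, \emph{Introduction to cyclotomic fields}. Second edition, Graduate Texts in Mathematics 83, Springer, 1997.

\bibitem{Yu} K. Yu, \emph{$p$-adic logarithmic forms and group varieties, III}. Forum Math. 19 (2007), 187--280.

\end{thebibliography}

\end{document}
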